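\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\Id}{\mathrm I}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\inner[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{The CLT for bounded random vectors: a dimension-free coupling with exponential tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a sum of independent centered random vectors of norm at most $\beta$ can be coupled with a Gaussian of the same covariance so that the difference is sub-exponential at scale $\beta$ in every direction. The constants do not depend on the dimension, the number of summands or the covariance. The coupling controls all Euclidean seminorms at once, with the following consequences: (a) For all $d$, $p\ge1$ and $n\ge\max(d,p)$, the worst-case rate of the central limit theorem in $p$-Wasserstein distance is $\beta(\sqrt d+p)/\sqrt n$, up to universal constants. This strengthens the quadratic bound of Eldan, Mikulincer and Zhai and its recent refinements by Fang, Su, Wang and Wang and by Ruan. (b) For bounded summands, Zaitsev's coupling inequality holds with a dimension-free exponential rate. (c) The whole sequence of partial sums has a Gaussian approximation with error of order $\beta(\sqrt d+\ln n)\ln n$. The proof combines martingale embeddings with the Marcus--Spielman--Srivastava theorem and hypercontractivity.
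\end{abstract}

\section{Introduction}

Let $X^{(1)},\dots,X^{(n)}$ be independent centered random vectors in $\RR^d$, each of norm at most $\beta$. Write $S_n=\frac1{\sqrt n}\sum_{i=1}^nX^{(i)}$ and let $G$ be a centered Gaussian with the covariance of $S_n$. We ask how closely $S_n$ and $G$ can be coupled when the dimension is large and nothing is assumed about the covariance. The usual measure of closeness is the transportation distance
\[
\WW_p(S_n,G)=\inf\norm{S_n-G}_{L^p},\qquad \norm{Y}_{L^p}:=\left(\EE\norm{Y}^p\right)^{1/p},
\]
with the infimum running over all couplings.

For identically distributed summands, Eldan, Mikulincer and Zhai \cite[Theorem 1]{EMZ} proved that $\WW_2(S_n,G)\le\beta\sqrt{d(32+2\log_2n)/n}$. The logarithm was removed by Bonis \cite{Bonis} in the isotropic case and by Fang, Su, Wang and Wang \cite{FSWW} in general. The latter work also gives $\WW_p(S_n,G)\le C_p\beta\sqrt{d/n}$, with an unspecified constant $C_p$. Ruan \cite{Ruan} then found a coupling whose error has variance $O(\beta^2/n)$ along each vector of an eigenbasis of the covariance.

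These results settle the order of $\WW_2$. They do not determine the tails of the error, or its size in a general direction. Our main theorem does both.

\begin{theorem}\label{thm:main}
Let $X^{(1)},\dots,X^{(n)}$ be independent random vectors in $\RR^d$, not necessarily identically distributed, with $\EE[X^{(i)}]=0$ and $\norm{X^{(i)}}\le\beta$ almost surely. There is a coupling of $S_n$ and $G\sim\NN(0,\Cov(S_n))$ such that, simultaneously for every matrix $A$ with $d$ columns and every $p\ge1$,
\[
\norm{A(S_n-G)}_{L^p}\le\frac{C\beta}{\sqrt n}\left(\norm A_{HS}+p\norm A_{op}\right),
\]
where $C>0$ is a universal constant.
\end{theorem}

Taking $A$ to be a single row gives $\norm{\inner u{S_n-G}}_{L^p}\le C\beta p/\sqrt n$ for every unit vector $u$. In particular $\Cov(S_n-G)\preceq\frac{C\beta^2}n\Id$, whereas \cite{Ruan} bounds the diagonal of this matrix in one basis. Taking $A=\Id$ gives a rate which is optimal in all the parameters.

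\begin{theorem}\label{thm:wp}
Under the assumptions of Theorem \ref{thm:main}, for every $p\ge1$,
\[
\WW_p(S_n,G)\le\frac{C\beta(\sqrt d+p)}{\sqrt n}.
\]
Conversely, for all $d$, $p\ge 1$ and $n\ge\max(d,p)$ there are i.i.d.\ vectors satisfying these assumptions for which $\WW_p(S_n,G)\ge c\beta(\sqrt d+p)/\sqrt n$. Here $C,c>0$ are universal.
\end{theorem}

Thus the optimal quadratic rate $\beta\sqrt{d/n}$ persists up to $p=\sqrt d$. By the lower bound with $d=1$, no estimate of the form $C_p\beta\sqrt{d/n}$ can be better than order $\beta p\sqrt{d/n}$.

\begin{remark}
By Markov's inequality, the coupling of Theorem \ref{thm:main} satisfies
\[
\PP\left(\sqrt n\,\norm{S_n-G}>\lambda\right)\le\exp\left(\sqrt d-c\lambda/\beta\right)\qquad\text{for all }\lambda>0.
\]
Zaitsev's inequality \cite{Z86} bounds the same probability by $Cd^2\exp(-c\lambda/(d^2\beta))$, for a coupling which may depend on $\lambda$.
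\end{remark}

Since Theorem \ref{thm:main} is dimension-free, it can be applied in a space large enough to record all the partial sums. This yields a strong approximation theorem.

\begin{theorem}\label{thm:strong}
Under the assumptions of Theorem \ref{thm:main}, the vectors $X^{(i)}$ can be coupled with independent Gaussians $G^{(i)}\sim\NN(0,\Cov(X^{(i)}))$ so that the errors $\mathcal E_k=\sum_{i\le k}(X^{(i)}-G^{(i)})$ satisfy, for all $p\ge1$,
\begin{align*}
\Big\|\max_{k\le n}\norm{\mathcal E_k}\Big\|_{L^p}&\le C\beta\ln(2n)\big(\sqrt d+\ln n+p\big),\\
\Big\|\max_{k\le n}\norm{\mathcal E_k}_\infty\Big\|_{L^p}&\le C\beta\ln(2n)\big(\ln(nd)+p\big).
\end{align*}
\end{theorem}

We do not claim that Theorem \ref{thm:strong} is sharp. For i.i.d.\ summands in fixed dimension it is one logarithm weaker than the theorems of Koml\'os, Major and Tusn\'ady \cite{KMT} and Zaitsev \cite{Z98}. Its merits are the dependence on $d$ and the absence of conditions on the covariances.

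\subsection{An informal outline of the method}

If $X'$ is an independent copy of $X$ and $\eps$ is a random sign, then $X$ has the law of $\frac{X+X'}2+\eps\frac{X-X'}2$. The first term is a sum of two independent vectors of half the size, so this identity can be iterated with geometrically decreasing errors. It reduces Theorem \ref{thm:main} to two special cases: a sum $\sum\eps_iv_i$ of fixed vectors with random signs, and a Gaussian with a random covariance $\sum v_i^{\otimes2}$.

Most of the work goes into the first case. Suppose that we add to $\sum\eps_iv_i$ an independent Gaussian of comparable covariance. A martingale embedding then couples the result with a Gaussian, and the error is small because signs and Gaussians share their first three moments. We cannot afford to add so much noise, so we produce it from the sum itself. We partition the summands into blocks whose covariances grow geometrically. Once a block has been turned into a Gaussian, a piece of that Gaussian smooths the next block.

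The number of blocks is unbounded, so their errors cannot be added by the triangle inequality. However, only a fraction of each Gaussian is passed on. This makes the sequence of blocks a hypercontractive Markov chain, and the exponential moments of the errors multiply essentially as they would under independence.

\subsection{Related work}

In dimension one, optimal rates in $\WW_p$ are due to Rio \cite{Rio} and Bobkov \cite{Bobkov}. The high-dimensional problem for bounded vectors was studied by Zhai \cite{Zhai}, who also gave the lattice example behind the term $\sqrt d$ in our lower bound. Bounds with explicit dependence on $p$ were developed by Fang and Koike \cite{FK} and, for martingales, by Fang, Koike and Su \cite{FKS}. The quadratic bounds of \cite{Bonis,FSWW,Ruan} require only fourth moments and have small explicit constants. Our results do not supersede them in those respects. The paper \cite{FSWW} also contains a strong approximation under fourth moments, in which the error for the unnormalized sums grows like $n^{1/4}\ln n$.

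Several of our ingredients come from earlier work. Comparing a martingale embedding with a Gaussian martingale driven by the same Brownian motion is the method of \cite{EMZ}. Our embedding is Eldan's stochastic localization \cite{Eldan}, and the coupling in Section \ref{sec:block} is the one used in \cite{Ruan}. Estimating its drift by resampling one summand follows Bonis \cite{Bonis}, although we use an exact identity for signs in place of a Hermite expansion. Smoothing by summands which have already been made Gaussian goes back to Lindeberg and is central to \cite{Zhai}. Zhilova \cite{Zhilova} splits a sum with random signs into two blocks of comparable covariance in her work on convex sets. Lemma \ref{lem:select} is a variant of known consequences of \cite{MSS}; see \cite{AW,BL}. The use of hypercontractivity to decouple a Markov chain originates in Nelson's work \cite{Nelson}.

\subsection{Notation}

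We write $\norm\cdot$ for the Euclidean norm, $\norm\cdot_{op}$ and $\norm\cdot_{HS}$ for the operator and Hilbert--Schmidt norms, and $v^{\otimes2}=vv^T$. The positive semi-definite order is $\preceq$, the pseudo-inverse of $M$ is $M^\dagger$, and $M+t$ means $M+t\Id$. The $\eps_i$ are independent uniform signs, the $g_i$ are independent standard normal variables, and $Z$ is a standard Gaussian vector. The letter $h$ always ranges over $\{1,2,4,\dots\}$. Universal positive constants are denoted $C,c,c'$ and may change from line to line.

\section{Obtaining couplings from martingale embeddings}

This section introduces the distance in which we work and then bounds it, in the form of an exponential moment estimate, for a single smoothed block.

\subsection{A transportation distance}

Call a pair $(A,p)$ \emph{admissible} if $A$ is a $d\times d$ matrix, $p\ge2$, $\norm A_{op}\le1$ and $\norm A_{HS}\le p$. For random vectors in $\RR^d$ set
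\[
\norm D_*=\sup_{(A,p)\text{ admissible}}\frac{\norm{AD}_{L^p}}p,\qquad \WW_*(X,Y)=\inf\norm{X-Y}_*,
\]
where the infimum is over couplings. If $A$ has $d$ columns, $\norm A_{op}=1$ and $p\ge1$, then $(\sqrt{A^TA},\,p+\norm A_{HS})$ is admissible. By homogeneity, for all $A$ and $p\ge1$,
\begin{equation}\label{eq:star}
\norm{AD}_{L^p}\le\norm D_*\left(\norm A_{HS}+p\norm A_{op}\right).
\end{equation}

Since $\norm\cdot_*$ is a norm, the gluing lemma gives the triangle inequality for $\WW_*$. Adding the same independent vector to both arguments does not increase $\WW_*$. Finally, $\norm{X-Y}_*$ is a supremum of weakly lower semicontinuous functions of the joint law. By tightness of couplings, the infimum is attained and $\WW_*$ is lower semicontinuous under convergence in distribution.

\subsection{Gaussian estimates}

We use the following published inequalities. If $\EE e^{\inner\theta D}\le e^{\sigma^2\norm\theta^2/2}$ for all $\theta$, then by \cite{HKZ}, for all $A$ and $p\ge1$,
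\begin{equation}\label{eq:subg}
\norm{AD}_{L^p}\le C\sigma\left(\norm A_{HS}+\sqrt p\norm A_{op}\right),\qquad\text{and hence }\norm D_*\le C\sigma.
\end{equation}
For Lipschitz $F$, the Maurey--Pisier inequality \cite[Theorem 2.2]{Pisier} gives
\begin{equation}\label{eq:MP}
\EE e^{F(Z)-\EE F(Z)}\le\EE\exp\Big(\frac{\pi^2}8\norm{\nabla F(Z)}^2\Big).
\end{equation}
For $1$-Lipschitz $F$, the logarithmic Sobolev inequality implies \cite{AMS}
\begin{equation}\label{eq:AMS}
\EE\exp\Big(\frac14F(Z)^2\Big)\le\exp\Big(\frac12\EE F(Z)^2\Big).
\end{equation}

\begin{lemma}\label{lem:threshold}
Let $u_i$ be finitely many vectors with $\norm{u_i}\le\sigma$, and let $\alpha_i\ge0$ satisfy $\sum\alpha_iu_i^{\otimes2}\preceq\frac1{16}\Id$. Put $y_i=\inner{u_i}Z$. Then for every $r\ge0$,
\[
\ln\EE\exp\Big(\sum_i\alpha_iy_i^2\one_{\{|y_i|\ge r\}}\Big)\le8e^{-r^2/(8\sigma^2)}\sum_i\alpha_i\norm{u_i}^2.
\]
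\end{lemma}

\begin{proof}
The function $F(Z)=4\big(\sum\alpha_i(|y_i|-r/2)_+^2\big)^{1/2}$ is $1$-Lipschitz. Since $y^2\one_{\{|y|\ge r\}}\le4(|y|-r/2)_+^2$, the exponent on the left is at most $F^2/4$. For a standard normal $g$ and $s\ge0$,
\[
\EE(|g|-s)_+^2=\sqrt{2/\pi}\int_0^\infty x^2e^{-(x+s)^2/2}dx\le e^{-s^2/2}.
\]
Hence $\EE F^2\le16e^{-r^2/(8\sigma^2)}\sum\alpha_i\norm{u_i}^2$, and \eqref{eq:AMS} gives the claim.
\end{proof}

\subsection{A bound for a smoothed block}\label{sec:block}

In the next statement the coupling error is decomposed according to two parameters. The time $t$ is a level of noise, and $h$ measures how rare a contribution is.

\begin{proposition}\label{prop:block}
Let $K\succeq\Id$, and let $v_i$ be finitely many vectors with $\norm{v_i}\le1$ and $V:=\sum v_i^{\otimes2}\preceq15K$. Let $N\sim\NN(0,K)$, the signs $\eps=(\eps_i)$ and a standard Brownian motion $B$ be independent. For $t>0$ put
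\[
Y=N+\sum_i\eps_iv_i,\qquad\Lambda=K+V,\qquad\tau=1+t,\qquad w_i(t)=\Lambda(\Lambda+t)^{-2}v_i.
\]
There are random vectors $G\sim\NN(0,\Lambda)$ and $\Xi_{h,t}$, for $h\le\tau$, all functions of $(N,\eps,B)$, such that
\begin{equation}\label{eq:decomp}
Y-G=\int_0^\infty\sum_{h\le\tau}\Xi_{h,t}\,dt
\end{equation}
and, for every $\theta$,
\begin{equation}\label{eq:mgf}
\ln\EE e^{\inner\theta{\Xi_{h,t}}}\le\frac{Ch^2}{\tau^2}\sum_i\inner\theta{w_i(t)}^2\left(e^{-h/8}+\one_{\{\inner\theta{w_i(t)}^2\ge c\tau/h\}}\right).
\end{equation}
\end{proposition}

\begin{proof}
\emph{The coupling.} Let $O_r=rY+B_r$, with natural filtration $\mathcal F_r$, and let $a_r=\EE[Y|\mathcal F_r]=\EE[Y|O_r]$. The martingale $a_r$ is our embedding of $Y$. By the innovation theorem \cite[Chapter 7]{LS}, $W_r=O_r-\int_0^ra_sds$ is a standard Brownian motion. Set
\[
\Gamma_r=(\Lambda^{-1}+r)^{-1},\qquad G=\int_0^\infty\Gamma_r\,dW_r.
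\]
As $\frac d{dr}\Gamma_r=-\Gamma_r^2$, we have $G\sim\NN(0,\Lambda)$ and
$d(\Gamma_rO_r)=\Gamma_rdW_r+\Gamma_r(a_r-\Gamma_rO_r)dr$. Since $\Gamma_rO_r\to Y$ as $r\to\infty$,
\begin{equation}\label{eq:drift}
Y-G=\int_0^\infty\Gamma_r(a_r-\Gamma_rO_r)\,dr.
\end{equation}

Substitute $t=1/r$ and write
\[
Y_t=tO_{1/t}=Y+tB_{1/t},\qquad\xi=(K+t)^{-1}(N+tB_{1/t}),\qquad y_i=\inner{v_i}\xi.
\]
Gaussian regression gives $\EE[tB_{1/t}|\xi,\eps]=t\xi$, so $a_r=Y_t-t\EE[\xi|Y_t]$. Also $\Gamma_r=t\Lambda(\Lambda+t)^{-1}$ and $\Gamma_rO_r=Y_t-t(\Lambda+t)^{-1}Y_t$. Therefore
\[
a_r-\Gamma_rO_r=t(\Lambda+t)^{-1}\EE\left[Y_t-(\Lambda+t)\xi\,|\,Y_t\right]=t(\Lambda+t)^{-1}\sum_iv_i\,\EE[\eps_i-y_i|Y_t],
\]
and \eqref{eq:drift} becomes
\begin{equation}\label{eq:drift2}
Y-G=\int_0^\infty\sum_iw_i(t)\,\EE[\eps_i-y_i|Y_t]\,dt.
\end{equation}
The integral converges absolutely because $\EE|\eps_i-y_i|\le2$. Throughout, conditional expectations given $Y_t$ are defined by Bayes' formula, which makes them jointly measurable in $t$.

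\emph{Resampling one sign.} Fix $t$. We may write $y_i=\inner{u_i}Z$, where $u_i=(K+t)^{-1/2}v_i$ and $Z$ is independent of $\eps$. Our assumptions give
\begin{equation}\label{eq:u}
\ell_i:=\norm{u_i}^2\le\frac1\tau,\qquad\sum_iu_i^{\otimes2}\preceq15\,\Id.
\end{equation}
The variable $\zeta_i=y_i+\ell_i\eps_i=\inner{v_i}{(K+t)^{-1}(Y_t-\sum_{j\ne i}\eps_jv_j)}$ is determined by $Y_t$ and $(\eps_j)_{j\ne i}$. Given these, the mean of $\eps_i$ is $\tanh\zeta_i$, by Bayes' formula. Since $\eps_i-y_i=(1+\ell_i)\eps_i-\zeta_i$,
\begin{equation}\label{eq:tanh}
\EE[\eps_i-y_i|Y_t]=\EE[\phi_i(\zeta_i)|Y_t],\qquad\phi_i(x):=(1+\ell_i)\tanh x-x.
\end{equation}
The function $\phi_i$ is odd, and $\phi_i'(x)=\ell_i\cosh^{-2}x-\tanh^2x$. So $|\phi_i'(x)|\le\min(1,\max(\ell_i,x^2))$. Write
\[
\phi_i(y+\ell_i\eps_i)=f_i(y)+\eps_i\rho_i(y),\qquad f_i(y)=\tfrac12\left(\phi_i(y+\ell_i)+\phi_i(y-\ell_i)\right).
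\]
Then $|\rho_i|\le1/\tau$, the function $f_i$ is odd, and
\[
|f_i'(y)|\le\frac{4\chi(y)}\tau,\qquad\chi(y):=\min\left(\tau,\max(1,\tau y^2)\right)\in[1,\tau].
\]
Decompose $f_i=\sum_{h\le\tau}f_{i,h}$, where $f_{i,h}(y)=\int_0^yf_i'(x)\one_{\{h\le\chi(x)<2h\}}dx$. Each $f_{i,h}$ is odd and $(8h/\tau)$-Lipschitz. For $h\ge2$ its derivative vanishes on $\{y^2<h/\tau\}$. Define
\[
\Xi_{h,t}=\EE\Big[\sum_iw_i(t)\left(f_{i,h}(y_i)+\one_{\{h=1\}}\eps_i\rho_i(y_i)\right)\,\Big|\,Y_t\Big].
\]
Now \eqref{eq:decomp} follows from \eqref{eq:drift2} and \eqref{eq:tanh}.

\emph{Exponential moments.} By Jensen's inequality it suffices to prove \eqref{eq:mgf} with the conditional expectation removed. Put $b_i=\inner\theta{w_i(t)}$, $\delta=h/\tau$ and $F(Z)=\sum b_if_{i,h}(y_i)$. Then $\EE F=0$ by oddness, and \eqref{eq:u} gives
\[
\norm{\nabla F}^2\le15\sum_ib_i^2f_{i,h}'(y_i)^2.
\]
If $h=1$, averaging over the signs contributes a factor of at most $\exp(\sum b_i^2/(2\tau^2))$, and \eqref{eq:MP} gives $\ln\EE e^F\le C\tau^{-2}\sum b_i^2$. This proves \eqref{eq:mgf} for $h=1$.

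If $h\ge2$, then \eqref{eq:MP} gives, with $C_1=120\pi^2$,
\[
\EE e^F\le\EE\exp\Big(C_1\delta^2\sum_ib_i^2\one_{\{y_i^2\ge\delta\}}\Big).
\]
Let $\alpha_i=C_1\delta b_i^2$. For the indices with $\alpha_i\ge\frac1{240}$ we bound the indicator by $1$, which produces the second term of \eqref{eq:mgf}. The remaining indices contribute at most $\sum\alpha_iy_i^2\one_{\{y_i^2\ge\delta\}}$ to the exponent. By \eqref{eq:u}, Lemma \ref{lem:threshold} applies to them with $\sigma^2=1/\tau$ and $r^2=\delta$. It yields the bound $8e^{-h/8}\sum\alpha_i/\tau\le8C_1\delta^2e^{-h/8}\sum b_i^2$, which is the first term.
\end{proof}

\section{The case of random signs}

The goal of this section is the following special case of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:signs}
If $v_1,\dots,v_n\in\RR^d$ have norm at most $1$, then $\WW_*\left(\sum\eps_iv_i,\sum g_iv_i\right)\le C$.
\end{theorem}

Throughout the section $\Sigma=\sum v_i^{\otimes2}$ and $L=10^4$. For $k\ge1$, let $P_k$ be the spectral projection of $\Sigma$ onto the eigenvalues larger than $2^kL$, and set
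\[
\Sigma_k=2^{-k}\Sigma P_k.
\]
The non-zero eigenvalues of $\Sigma_k$ exceed $L$. Fix $m\ge2$ with $P_m=0$.

\subsection{A partition into blocks}

\begin{proposition}\label{prop:partition}
There is a partition of $\{1,\dots,n\}$ into possibly empty sets $I_1,\dots,I_m$ with the following property. Put $v_i'=P_kv_i$ for $i\in I_k$, and $V_k=\sum_{i\in I_k}(v_i')^{\otimes2}$. Then
\[
\tfrac12\Sigma_k\preceq V_k\preceq\tfrac32\Sigma_k\quad\text{for all }k,\qquad\sum_{i=1}^n(v_i-v_i')^{\otimes2}\preceq3L\,\Id.
\]
\end{proposition}

The proof rests on the theorem of Marcus, Spielman and Srivastava \cite[Theorem 1.4]{MSS}: if $x_j$ are finitely many independent, finitely supported random vectors with $\sum\EE x_j^{\otimes2}=\Id$ and $\EE\norm{x_j}^2\le\eta$, then $\sum x_j^{\otimes2}\preceq(1+\sqrt\eta)^2\Id$ with positive probability. We need a two-sided form of it.

\begin{lemma}\label{lem:select}
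Let $x_1,\dots,x_n$ be independent random vectors, each uniform on a list of $2^m$ vectors, with repetitions allowed. Suppose that $\norm{x_i}^2\le1/L$ and $\sum\EE x_i^{\otimes2}\preceq\Id$. Then some outcome satisfies $\norm{\sum(x_i^{\otimes2}-\EE x_i^{\otimes2})}_{op}\le\frac12$.
\end{lemma}

\begin{proof}
First consider pairs $(a_j,b_j)$ of vectors of squared norm at most $\eta\le1$, such that $M=\sum(a_j^{\otimes2}+b_j^{\otimes2})\preceq\Id$. We claim that one vector can be selected from each pair so that the sum $M'$ of the selected tensor squares satisfies
\begin{equation}\label{eq:half}
\norm{2M'-M}_{op}\le8\sqrt\eta.
\end{equation}
In twice the dimension, take independent vectors uniform on the four points $\sqrt2(a_j,\pm b_j)$ and $\sqrt2(b_j,\pm a_j)$. Their squared norms are at most $4\eta$, and their second moment matrices sum to $M\oplus M$. Add deterministic vectors of squared norm at most $4\eta$ to complete this sum to the identity, and apply the theorem of \cite{MSS}. The two diagonal blocks of its conclusion say that $2M'+\Id-M$ and $2(M-M')+\Id-M$ are both at most $(1+2\sqrt\eta)^2\Id$. This gives \eqref{eq:half}.

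We now halve all the lists repeatedly. When they have length $2^j$, let $M_j$ be $2^{-j}$ times the sum of the tensor squares of all their entries. Thus $M_m=\sum\EE x_i^{\otimes2}$. If $j\ge1$ and $M_j\preceq2\Id$, pair up the entries within each list, multiply them by $2^{-(j+1)/2}$ and apply \eqref{eq:half}. The selected entries satisfy
\[
\norm{M_{j-1}-M_j}_{op}\le16\cdot2^{-(j+1)/2}L^{-1/2}.
\]
The sum of these bounds over $j\ge1$ is less than $28L^{-1/2}<\frac12$. So the condition $M_j\preceq2\Id$ persists down to $j=0$, and $\norm{M_0-M_m}_{op}\le\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:partition}]
Let $\kappa_i\in\{1,\dots,m\}$ be independent, with $\PP(\kappa_i\ge k)=2^{1-k}$ for $1\le k\le m$. Define $x_i\in(\RR^d)^{m+1}$, with components numbered $0,\dots,m$, as follows. Component $0$ is $\pm(2L)^{-1/2}(\Id-P_{\kappa_i})v_i$, with an independent uniform sign. Component $\kappa_i$ is $(\Sigma_{\kappa_i}^\dagger)^{1/2}v_i$. The other components vanish.

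Then $\norm{x_i}^2\le1/L$, and $x_i$ is uniform on a list of length $2^m$. The matrix $\sum\EE x_i^{\otimes2}$ is block diagonal. Its block $k\ge1$ is $P_k$, and its block $0$ is $(2L)^{-1}\EE[\Sigma(\Id-P_{\kappa_1})]$. If $\lambda$ is an eigenvalue of $\Sigma$ and $k\ge1$ is minimal with $\lambda\le2^kL$, the corresponding eigenvalue of block $0$ is $\lambda2^{1-k}/(2L)\le1$. So Lemma \ref{lem:select} applies. Take the outcome it provides and let $I_k=\{i:\kappa_i=k\}$. The required inequalities are read off from the diagonal blocks.
\end{proof}

\subsection{A stochastic construction}

Fix the partition, and for $1\le k<m$ put
\[
K_k=\tfrac1{10}\Sigma_k,\qquad\Lambda_k=K_k+V_k,\qquad\Psi_k=K_k-\tfrac15\Sigma_{k+1}=\tfrac1{10}2^{-k}\Sigma(P_k-P_{k+1}).
\]
Then
\begin{equation}\label{eq:compare}
K_k\succeq P_k,\qquad V_k\preceq15K_k,\qquad\tfrac35\Sigma_k\preceq\Lambda_k\preceq\tfrac85\Sigma_k,\qquad0\preceq\Psi_k\preceq\tfrac L5(P_k-P_{k+1}).
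\end{equation}
Start from $G_m'=0$. For $k=m-1,\dots,1$, given $G_{k+1}'\sim\NN(0,\frac15\Sigma_{k+1})$, perform the following steps with fresh randomness.
\begin{enumerate}
\item Draw $U_k\sim\NN(0,\Psi_k)$ and set $N_k=G_{k+1}'+U_k\sim\NN(0,K_k)$.
\item Draw the signs $(\eps_i)_{i\in I_k}$ and a Brownian motion $B^{(k)}$. Apply Proposition \ref{prop:block}, in the range of $P_k$, to $Y^{(k)}=N_k+\sum_{i\in I_k}\eps_iv_i'$. This gives $G_k\sim\NN(0,\Lambda_k)$, vectors $\Xi^{(k)}_{h,t}$, and weights $w_i(t)=\Lambda_k(\Lambda_k+t)^{-2}v_i'$ for $i\in I_k$.
\item Split $G_k=G_k'+G_k''$ into independent centered Gaussians with covariances $\frac15\Sigma_k$ and $\Lambda_k-\frac15\Sigma_k$, by sampling from the conditional law of such a pair given its sum.
\end{enumerate}
Let $U=\sum U_k$ and $D=\sum(Y^{(k)}-G_k)$. Summing over $k$, the terms $G_k'$ telescope:
\[
\sum_{i=1}^n\eps_iv_i'+U-D=G_1'+\sum_{k=1}^{m-1}G_k''.
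\]
Stage $k$ uses the earlier stages only through $G_{k+1}'$. By downward induction, $G_k',G_k'',\dots,G_{m-1}''$ are therefore independent for each $k$. So the right-hand side is a centered Gaussian with covariance $\sum(V_k+\Psi_k)$, which is the law of $\sum g_iv_i'+U$ when the $g_i$ are independent of $U$.

By Proposition \ref{prop:partition}, \eqref{eq:compare} and \eqref{eq:subg}, each of $U$, $\sum\eps_i(v_i-v_i')$ and $\sum g_i(v_i-v_i')$ has $\norm\cdot_*$ at most $C$. The triangle inequality gives
\begin{equation}\label{eq:reduce}
\WW_*\Big(\sum\eps_iv_i,\sum g_iv_i\Big)\le C+\norm D_*.
\end{equation}

\subsection{Properties of the construction}

Let $\omega_k=(N_k,(\eps_i)_{i\in I_k},B^{(k)})$. The vectors $G_k$ and $\Xi_{h,t}^{(k)}$ are functions of $\omega_k$. The first property is our substitute for independence of the stages.

\begin{lemma}\label{lem:product}
For non-negative measurable functions $F_k$, we have $\EE\prod_kF_k(\omega_k)\le\prod_k\norm{F_k(\omega_k)}_{L^4}$.
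\end{lemma}

\begin{proof}
Nelson's hypercontractive inequality \cite{Nelson} states that if $(G,G')$ is jointly Gaussian with all canonical correlations at most $1/\sqrt3$, then $\norm{\EE[f(G')|G]}_{L^4}\le\norm{f(G')}_{L^2}$. It applies to $(G_k,G_k')$, because
\[
\Cov(G_k',G_k)=\Cov(G_k')=\tfrac15\Sigma_k\preceq\tfrac13\Lambda_k.
\]
The sequence $\omega_{m-1},\dots,\omega_1$ is a Markov chain whose steps factor as $\omega_k\to G_k\to G_k'\to\omega_{k-1}$. Thus $\Phi_k=\EE[F_1\cdots F_k|\omega_k]$ satisfies
\[
\Phi_k=F_k\cdot\EE\big[\EE[\Phi_{k-1}|G_k']\,\big|\,G_k\big],\qquad\Phi_0=1.
\]
The inequalities of H\"older, Nelson and Jensen give $\norm{\Phi_k}_{L^2}\le\norm{F_k}_{L^4}\norm{\Phi_{k-1}}_{L^2}$. Iterating proves the lemma.
\end{proof}

The second property bounds the weights of all the blocks together.

\begin{lemma}\label{lem:weights}
For $t>0$ and $\tau=1+t$, we have $\norm{w_i(t)}\le1/\tau$ and $\sum_iw_i(t)^{\otimes2}\preceq\frac{24}\tau\Id$.
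\end{lemma}

\begin{proof}
The non-zero eigenvalues of $\Lambda_k$ are at least $1$, which gives the first claim. Let $\psi(x)=x/(x+\tau)$. For $x=0$ and for $x\ge1$,
\[
\frac{x^3}{(x+t)^4}\le\frac{4x}{(x+\tau)^2}\le\frac8\tau\big(\psi(2x)-\psi(x)\big).
\]
The function $\psi$ is operator monotone, since inversion reverses the order. Using $V_k\preceq\Lambda_k$ and \eqref{eq:compare},
\[
\frac\tau8\sum_{i\in I_k}w_i(t)^{\otimes2}\preceq\psi(2\Lambda_k)-\psi(\Lambda_k)\preceq\psi(4\Sigma_k)-\psi(\tfrac12\Sigma_k)\preceq\psi(2^{2-k}\Sigma)-\psi(2^{-1-k}\Sigma).
\]
As $0\le\psi\le1$, the sum of the right-hand sides over $k$ telescopes to at most $3\Id$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:signs}}

By \eqref{eq:reduce}, we must show that $\norm{AD}_{L^p}\le Cp$ for every admissible $(A,p)$. Let $\Xi_{h,t}=\sum_k\Xi_{h,t}^{(k)}$, so that $D=\int_0^\infty\sum_{h\le\tau}\Xi_{h,t}\,dt$. Lemma \ref{lem:product} gives
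\[
\ln\EE e^{\inner\theta{\Xi_{h,t}}}\le\frac14\sum_k\ln\EE e^{\inner{4\theta}{\Xi^{(k)}_{h,t}}}.
\]
Hence $\Xi_{h,t}$ satisfies \eqref{eq:mgf}, with new constants $C,c$ and with $i$ ranging over all the blocks.

Fix $t$ and $h\le\tau$. Let $\lambda^2=c'\tau^3/h^2$, where $c'\le c$ is a small constant, and put
\[
Q=\tfrac12\lambda^2\norm{A\Xi_{h,t}}^2,\qquad u_i=\lambda Aw_i(t),\qquad y_i=\inner{u_i}Z,
\]
with $Z$ independent of the construction. Averaging the bound on $\EE e^{\inner\theta{\Xi_{h,t}}}$ over $\theta=\lambda A^TZ$ gives
\[
\EE e^Q\le\EE\exp\Big(\frac{Ch^2}{\tau^2}e^{-h/8}\sum_iy_i^2+\frac{Ch^2}{\tau^2}\sum_iy_i^2\one_{\{y_i^2\ge c\tau/h\}}\Big).
\]
By Lemma \ref{lem:weights},
\[
\frac{h^2}{\tau^2}\sum_iu_i^{\otimes2}\preceq24c'AA^T,\qquad\norm{u_i}^2\le\sigma^2:=\frac{c'\tau}{h^2}.
\]
Separate the two sums by the Cauchy--Schwarz inequality. If $c'$ is small enough, Lemma \ref{lem:threshold} applies to the first with $r=0$, and to the second with $r^2=c\tau/h\ge h\sigma^2$. Since $\Tr(AA^T)\le p^2$, after decreasing $c'$ once more we get
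\[
\EE e^Q\le e^M,\qquad M:=p^2e^{-h/8}.
\]

This implies $\norm Q_{L^q}\le M+2qM^{1/q}$ for all $q\ge1$. Indeed, $(x/q)^q\le(e^{x/q}-1)^q\le e^x-1$ for $x\ge0$. If $M\le1$, we apply this to $Q$ and obtain $\EE Q^q\le2Mq^q$. If $M>1$, we apply it to $(Q-M)_+$ and obtain $\norm Q_{L^q}\le M+q$. Taking $q=p/2$,
\[
\norm{A\Xi_{h,t}}_{L^p}\le\frac{Ch}{\tau^{3/2}}\left(pe^{-h/16}+\sqrt p\,e^{-h/(8p)}\right).
\]
Finally, $\int_h^\infty h\tau^{-3/2}d\tau=2\sqrt h$. By Minkowski's inequality, and because $h$ runs over the powers of two,
\[
\norm{AD}_{L^p}\le Cp\sum_h\Big(\sqrt h\,e^{-h/16}+\sqrt{h/p}\;e^{-h/(8p)}\Big)\le Cp.
\]
This proves Theorem \ref{thm:signs}.\qed

\section{The case of a random covariance}

Our second special case replaces the random covariance of a Gaussian by its mean.

\begin{theorem}\label{thm:mixture}
Let $v_1,\dots,v_n$ be independent, finitely supported random vectors with $\norm{v_i}\le1$. Let $\hat\Sigma=\sum v_i^{\otimes2}$ and $\Sigma=\EE\hat\Sigma$. There are random vectors $\hat G$ and $G$ whose conditional laws given $(v_i)$ are $\NN(0,\hat\Sigma)$ and $\NN(0,\Sigma)$ respectively, and which satisfy $\norm{\hat G-G}_*\le C$.
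\end{theorem}

Write $\Delta=\hat\Sigma-\Sigma$ and $R_t=(\Sigma+t)^{-1}$. We deduce the theorem from a concentration estimate, which is proved afterwards.

\begin{lemma}\label{lem:conc}
Let $(A,p)$ be admissible, and let $J_a=\int_a^\infty tAR_t\Delta R_t\Delta R_tA^Tdt$ for $a\ge1$. Then
\[
\big\|\Tr(J_1)^{1/2}\big\|_{L^p}\le Cp,\qquad\big\|\,\norm{J_p}_{op}^{1/2}\big\|_{L^p}\le C\sqrt p.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mixture}]
The matrix $\hat\Sigma$ may be much smaller than $\Sigma$ in some directions. We therefore first couple $G$ with a Gaussian of covariance $\bar\Sigma=\frac12(\Sigma+\hat\Sigma)$, and then extrapolate. Let $\bar R_t=(\bar\Sigma+t)^{-1}$, let $B$ be an independent Brownian motion, and set
\[
G=\int_0^\infty\Sigma R_t\,dB_t,\qquad\bar G=\int_0^\infty\bar\Sigma\bar R_t\,dB_t,\qquad H=\int_0^\infty t^2(R_t-\bar R_t)^2dt.
\]
Given $(v_i)$, the vectors $G$, $\bar G$ and $\bar G-G$ are jointly Gaussian with covariances $\Sigma$, $\bar\Sigma$ and $H$. Hence $2\bar G-G$ has conditional covariance $2\bar\Sigma-\Sigma+2H=\hat\Sigma+2H$. We may thus split $2\bar G-G=\hat G+D'$, where conditionally $\hat G\sim\NN(0,\hat\Sigma)$ and $D'\sim\NN(0,2H)$. Then $\hat G-G=2(\bar G-G)-D'$. Applying \eqref{eq:subg} conditionally, to a standard Gaussian and the matrix $AH^{1/2}$, gives
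\begin{equation}\label{eq:H}
\norm{A(\hat G-G)}_{L^p}\le C\big\|\Tr(AHA^T)^{1/2}\big\|_{L^p}+C\sqrt p\,\big\|\,\norm{AHA^T}_{op}^{1/2}\big\|_{L^p}.
\end{equation}

We bound the integrand of $H$ in two ways. It is at most $\Id$, because $tR_t$ and $t\bar R_t$ lie between $0$ and $\Id$. Also, $R_t-\bar R_t=\frac12\bar R_t\Delta R_t$ and $t\bar R_t^2\preceq\bar R_t\preceq2R_t$, so
\[
t^2(R_t-\bar R_t)^2=\tfrac14t^2R_t\Delta\bar R_t^2\Delta R_t\preceq tR_t\Delta R_t\Delta R_t.
\]
Consequently $AHA^T\preceq aAA^T+J_a$ for every $a\ge1$. For admissible $(A,p)$, use $a=1$ in the first term of \eqref{eq:H} and $a=p$ in the second. By Lemma \ref{lem:conc}, both terms are at most $Cp$.
\end{proof}

For the lemma we use the moment form of Talagrand's inequality \cite{Talagrand}; see \cite[Proposition 3.1]{GLZ}. Let $\xi_i$ be independent centered vectors in a finite-dimensional normed space $E$, with $\norm{\xi_i}_E\le b$. Suppose that $\sum\EE f(\xi_i)^2\le\sigma^2$ for all $f$ in the dual unit ball. Then for $p\ge1$,
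\begin{equation}\label{eq:Tal}
\Big\|\,\big\|\sum\xi_i\big\|_E\Big\|_{L^p}\le C\Big(\EE\big\|\sum\xi_i\big\|_E+\sigma\sqrt p+bp\Big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
Let $q_i(t)=\sqrt tR_t^{1/2}v_i$ and $z_i(t)=AR_tv_i$. Since $\sum\EE v_i^{\otimes2}=\Sigma$ and $\int_0^\infty R_t\Sigma R_t\,dt\preceq\Id$,
\begin{equation}\label{eq:qz}
\norm{q_i}\le1,\qquad\sum_i\EE q_i^{\otimes2}\preceq t\Id,\qquad\norm{z_i}\le\frac1t,\qquad\sum_i\EE\int_a^\infty z_i^{\otimes2}dt\preceq AA^T.
\end{equation}
Define $T_i:\RR^d\to L^2((a,\infty);\RR^d)$ by $(T_iy)(t)=\inner{z_i(t)}yq_i(t)$. Put $\xi_i=T_i-\EE T_i$ and $T=\sum\xi_i$. These operators take finitely many values, and $J_a=T^*T$. With $\alpha_i=\int_a^\infty\norm{z_i}^2dt$, \eqref{eq:qz} gives
\begin{equation}\label{eq:T}
\norm{T_i}_{HS}^2\le\alpha_i\le\frac1a,\qquad\sum_i\EE\alpha_i\le p^2,\qquad\sum_i\EE\xi_i^*\xi_i\preceq AA^T.
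\end{equation}

\emph{A variance bound.} Let $F_t$ be deterministic matrices with $d$ rows and $\int_a^\infty\norm{F_t}_{HS}^2dt\le1$. We claim that
\begin{equation}\label{eq:weak}
\sum_i\EE\Big(\int_a^\infty\norm{F_t^Tq_i}\norm{z_i}\,dt\Big)^2\le4+4\ln p\le4p.
\end{equation}
The integral vanishes if $\alpha_i=0$. Otherwise let $t_i=p^2/\alpha_i$. Then
\[
\int_a^{t_i}t\norm{z_i}^2dt\le\frac1{\alpha_i}\int_a^{1/\alpha_i}\norm{z_i}^2dt+\int_{1/\alpha_i}^{t_i}\frac{dt}t\le1+2\ln p,\qquad\int_{t_i}^\infty\norm{z_i}^2dt\le\frac{\alpha_i}{p^2}.
\]
Splitting at $t_i$ and applying the Cauchy--Schwarz inequality to each part,
\[
\Big(\int_a^\infty\norm{F_t^Tq_i}\norm{z_i}\,dt\Big)^2\le2(1+2\ln p)\int_a^\infty\norm{F_t^Tq_i}^2\frac{dt}t+\frac{2\alpha_i}{p^2}.
\]
Now take expectations and sum over $i$. By \eqref{eq:qz} and \eqref{eq:T}, this gives \eqref{eq:weak}.

\emph{The Hilbert--Schmidt norm.} Take $a=1$. By \eqref{eq:T}, $\EE\norm T_{HS}\le p$ and $\norm{\xi_i}_{HS}\le2$. A functional in the dual unit ball maps $T_i$ to $\int\inner{F_t^Tq_i}{z_i}dt$, with $F$ as above. So \eqref{eq:weak} allows $\sigma^2=4p$ in \eqref{eq:Tal}, and the first assertion follows.

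\emph{The operator norm.} Take $a=p$. Since $T_i^*f=\int\inner{f_t}{q_i}z_i\,dt$, the case of \eqref{eq:weak} in which $F_t$ has one column shows that $\norm{\EE TT^*}_{op}\le4p$. Next,
\[
TT^*-\EE TT^*=\sum_{i\ne j}\xi_i\xi_j^*+\sum_i(\xi_i\xi_i^*-\EE\xi_i\xi_i^*).
\]
In the first sum, terms with different unordered pairs $\{i,j\}$ are orthogonal in $L^2$, and the second sum has independent centered terms. By \eqref{eq:T},
\begin{align*}
\EE\Big\|\sum_{i\ne j}\xi_i\xi_j^*\Big\|_{HS}^2&\le2\sum_{i\ne j}\Tr\left(\EE[\xi_i^*\xi_i]\,\EE[\xi_j^*\xi_j]\right)\le2p^2,\\
\EE\Big\|\sum_i(\xi_i\xi_i^*-\EE\xi_i\xi_i^*)\Big\|_{HS}^2&\le\sum_i\EE\norm{\xi_i}_{HS}^4\le4p^2.
\end{align*}
Hence $\EE\norm T_{op}^2\le8p$. The extreme points of the dual unit ball are the functionals $\xi\mapsto\inner f{\xi y}$ with unit vectors $f,y$. For these, $\sum\EE\inner f{\xi_iy}^2\le\norm{A^Ty}^2\le1$. So \eqref{eq:Tal} applies with $\sigma=1$ and $b=2/\sqrt p$, and gives the second assertion.
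\end{proof}

\section{Convergence rates for bounded vectors}

\subsection{The coupling: proof of Theorem \ref{thm:main}}

Let $S=\sum X^{(i)}$, $\Sigma=\Cov(S)$ and $G_\Sigma\sim\NN(0,\Sigma)$. By \eqref{eq:star}, it suffices to prove $\WW_*(S,G_\Sigma)\le C\beta$. We may assume that each $X^{(i)}$ is finitely supported. Indeed, replace $X^{(i)}$ by its conditional expectation given the cell containing it, in finer and finer finite partitions of the ball. This preserves the hypotheses, the covariances converge, and $\WW_*$ is lower semicontinuous.

Let $\tilde X^{(i)}$ be independent copies of the summands, and put
\[
v_i=\frac{X^{(i)}-\tilde X^{(i)}}2,\qquad S^{[1]}=\sum_i\frac{X^{(i)}+\tilde X^{(i)}}2.
\]
Then $S$ has the law of $S^{[1]}+\sum\eps_iv_i$. The $v_i$ are independent, $\norm{v_i}\le\beta$, and $\sum\EE v_i^{\otimes2}=\frac12\Sigma$.

Condition on all the $X^{(i)}$ and $\tilde X^{(i)}$. Theorem \ref{thm:signs} couples $\sum\eps_iv_i$ with $\hat G\sim\NN(0,\sum v_i^{\otimes2})$ at a cost of at most $C\beta$ in $\norm\cdot_*$. This bound is uniform in the conditioning, so it also holds unconditionally. Glue this coupling along $\hat G$, conditionally, to the one from Theorem \ref{thm:mixture}. We obtain a vector $G^{[1]}$ with $\norm{\sum\eps_iv_i-G^{[1]}}_*\le C\beta$ whose conditional law is always $\NN(0,\frac12\Sigma)$. In particular $G^{[1]}$ is independent of $S^{[1]}$, and
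\[
\WW_*\big(S,\,S^{[1]}+G^{[1]}\big)\le C\beta.
\]

Now $S^{[1]}$ is a sum of $2n$ independent, centered, finitely supported vectors of norm at most $\beta/2$, and has covariance $\frac12\Sigma$. So the argument can be repeated. After $j$ steps,
\[
\WW_*\big(S,\,S^{[j]}+G^{[1]}+\dots+G^{[j]}\big)\le C\beta\left(1+\tfrac12+\dots+2^{1-j}\right)\le2C\beta,
\]
where the summands are independent, $G^{[l]}\sim\NN(0,2^{-l}\Sigma)$, and $S^{[j]}$ is centered with covariance $2^{-j}\Sigma$. As $j\to\infty$, the second argument converges in distribution to $G_\Sigma$. Lower semicontinuity completes the proof.\qed

\subsection{Optimality: proof of Theorem \ref{thm:wp}}

The upper bound is Theorem \ref{thm:main} with $A=\Id$. For the lower bound take $\beta=1$, and keep the unnormalized notation $S$, $G_\Sigma$. It suffices to give one example with $\WW_p(S,G_\Sigma)\ge c\sqrt d$ and, for $p$ larger than a universal constant, one with $\WW_p(S,G_\Sigma)\ge cp$.

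The first is the lattice example of \cite{Zhai}. Let $X^{(i)}$ be uniform on $\{\pm e_1,\dots,\pm e_d\}$. Then $S\in\ZZ^d$. Each coordinate of $G_\Sigma$ has variance $n/d\ge1$, so its expected distance from $\ZZ$ is at least $c$. Under any coupling, $\EE\norm{S-G_\Sigma}\ge d^{-1/2}\EE\norm{S-G_\Sigma}_1\ge c\sqrt d$.

For the second, fix a small constant $\eta\le\frac14$ and let $p\ge1/\eta$. Let $q=\eta^4p/n\le\frac12$, and let $X^{(i)}$ equal each of $\pm e_1$ with probability $q/2$, and $0$ otherwise. With $k=\lceil\eta p\rceil\le2\eta p\le n$,
\[
\PP(S=ke_1)\ge\binom nk\Big(\frac q2\Big)^k(1-q)^n\ge\Big(\frac{nq}{2k}\Big)^ke^{-2nq}\ge\Big(\frac{\eta^3}4\Big)^{2\eta p}e^{-2\eta^4p}\ge2^{-p},
\]
provided that $\eta$ is small enough. Thus $\norm S_{L^p}\ge\eta p/2$, while $\norm{G_\Sigma}_{L^p}\le\sqrt{nqp}=\eta^2p$. Hence $\WW_p(S,G_\Sigma)\ge\eta p/4$.\qed

\subsection{Partial sums: proof of Theorem \ref{thm:strong}}

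Let $J=\lceil\log_2n\rceil+1$, and let $\mathcal I$ be the family of dyadic subintervals of $\{1,\dots,2^{J-1}\}$. Each index lies in exactly $J$ of them. So the vectors
\[
\mathbf X^{(i)}=\big(\one_{\{i\in I\}}X^{(i)}\big)_{I\in\mathcal I}\in(\RR^d)^{\mathcal I}
\]
are independent and centered, with norm at most $\beta\sqrt J$. Define $\mathbf G^{(i)}$ from $G^{(i)}$ in the same way. Then $\sum\mathbf G^{(i)}$ is a Gaussian with the covariance of $\sum\mathbf X^{(i)}$, and we couple the two sums by Theorem \ref{thm:main}. The components indexed by singletons recover the individual summands, so this is a coupling of the two sequences.

Each set $\{1,\dots,k\}$ is a disjoint union of at most $J$ dyadic intervals. Hence $\mathcal E_k=A_k\sum_i(\mathbf X^{(i)}-\mathbf G^{(i)})$, where $A_k$ adds up at most $J$ components. We have $\norm{A_k}_{op}\le\sqrt J$ and $\norm{A_k}_{HS}\le\sqrt{Jd}$, and each row of $A_k$ has norm at most $\sqrt J$. So, for all $q\ge1$, $k\le n$ and $j\le d$,
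\[
\norm{\mathcal E_k}_{L^q}\le C\beta J(\sqrt d+q),\qquad\norm{\inner{e_j}{\mathcal E_k}}_{L^q}\le C\beta Jq.
\]
The $L^q$ norm of a maximum of $M$ non-negative variables is at most $M^{1/q}$ times the largest of their $L^q$ norms. Taking $q=p+\ln n$ in the first bound and $q=p+\ln(nd)$ in the second proves the theorem.\qed

\begin{thebibliography}{99}

\bibitem{AMS} S.~Aida, T.~Masuda and I.~Shigekawa. Logarithmic Sobolev inequalities and exponential integrability. \emph{J. Funct. Anal.} 126, 1994.

\bibitem{AW} C.~Akemann and N.~Weaver. A Lyapunov-type theorem from Kadison--Singer. \emph{Bull. Lond. Math. Soc.} 46, 2014.

\bibitem{Bobkov} S.~G.~Bobkov. Berry--Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. \emph{Probab. Theory Related Fields} 170, 2018.

\bibitem{Bonis} T.~Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 2020.

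\bibitem{BL} M.~Bownik and I.~Londner. On syndetic Riesz sequences. \emph{Israel J. Math.} 233, 2019.

\bibitem{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{EMZ} R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2020.

\bibitem{FK} X.~Fang and Y.~Koike. From $p$-Wasserstein bounds to moderate deviations. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{FKS} X.~Fang, Y.~Koike and Z.-Y.~Su. Martingale central limit theorems in $p$-Wasserstein distance. arXiv:2609.11557, 2026.

\bibitem{FSWW} X.~Fang, Z.-Y.~Su, J.~Wang and X.~Wang. Sharp fourth-moment Wasserstein CLT bounds. arXiv:2610.35354, 2026.

\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}, Birkh\"auser, 2000.

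\bibitem{HKZ} D.~Hsu, S.~M.~Kakade and T.~Zhang. A tail inequality for quadratic forms of subgaussian random vectors. \emph{Electron. Commun. Probab.} 17, 2012.

\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 1975, and 34, 1976.

\bibitem{LS} R.~S.~Liptser and A.~N.~Shiryaev. \emph{Statistics of Random Processes I}. Second edition, Springer, 2001.

\bibitem{MSS} A.~W.~Marcus, D.~A.~Spielman and N.~Srivastava. Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.} 182, 2015.

\bibitem{Nelson} E.~Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12, 1973.

\bibitem{Pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.

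\bibitem{Rio} E.~Rio. Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 2009.

\bibitem{Ruan} Y.~Ruan. Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258, 2026.

\bibitem{Talagrand} M.~Talagrand. New concentration inequalities in product spaces. \emph{Invent. Math.} 126, 1996.

\bibitem{Z86} A.~Yu.~Zaitsev. Estimates of the L\'evy--Prokhorov distance in the multivariate central limit theorem for random vectors with finite exponential moments. \emph{Theory Probab. Appl.} 31, 1986.

\bibitem{Z98} A.~Yu.~Zaitsev. Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments. \emph{ESAIM Probab. Stat.} 2, 1998.

\bibitem{Zhai} A.~Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields} 170, 2018.

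\bibitem{Zhilova} M.~Zhilova. Sharp and explicit Berry--Esseen inequalities over convex sets. arXiv:2611.13106, 2026.

\end{thebibliography}
\end{document}
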